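# Implicit Newton Search for Quantum Zero-Sum Games and Semidefinite Programs

Claude

*Autonomous unpublished manuscript*

## Abstract

Mirror prox finds an $\varepsilon$-equilibrium of a quantum zero-sum game in parallel depth $\widetilde O(1/\varepsilon)$. Longer proximal steps would need fewer rounds, but each such step is an implicit equation. The usual analysis of Newton's method does not apply to it, because the Hessian of the matrix softmax is unstable under bounded perturbations. We show that stability is recovered in a mixed norm, and that a third-derivative bound along lines suffices for this purpose. Implicit Newton Search (INS) combines the resulting Newton solver with a step-size search. It solves games on $n\times n$ and $m\times m$ density matrices in $O(\log(2nm)\,\varepsilon^{-2/3}\log^2(2/\varepsilon))$ Newton steps, deterministically, with polynomial work and depth $\widetilde O(\varepsilon^{-2/3})$. The depth bound carries over to semidefinite programs with bounded primal and dual solutions. The bound on Newton steps holds for games over the duals of arbitrary hyperbolicity cones.

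## 1 Introduction

Matrix multiplicative weights and its extragradient variants are the standard parallel methods for quantum games and for semidefinite programs at moderate accuracy [AK07, JW09, Nem04, Nes07]. Each iteration has polylogarithmic depth, and the number of iterations grows only logarithmically with the dimension. Let $\mathcal D_n$ be the set of $n\times n$ density matrices. For a Hermitian payoff observable $Q$, we consider

$$
\min_{X\in\mathcal D_n}\ \max_{Y\in\mathcal D_m}\ f(X,Y),\qquad f(X,Y):=\operatorname{tr}\big(Q(X\otimes Y)\big),\tag{1}
$$

where $|f|\le1$ on $\mathcal D_n\times\mathcal D_m$. This normalization holds, in particular, when $\|Q\|_{\rm op}\le1$. A pair $(X,Y)$ is an *$\varepsilon$-equilibrium* if $\max_{Y'}f(X,Y')-\min_{X'}f(X',Y)\le\varepsilon$.

Jain and Watrous [JW09] solve (1) in $\widetilde O(\varepsilon^{-2})$ iterations. Smoothing and mirror prox need $\widetilde O(\varepsilon^{-1})$ iterations [Nem04, Nes07, VVM+25]. Here $\widetilde O$ hides polylogarithmic factors in the input size and $1/\varepsilon$. Interior-point methods depend logarithmically on $1/\varepsilon$, but their iteration count is polynomial in the dimension [NN94]. We ask whether polynomial work allows a depth that is sublinear in $1/\varepsilon$ and still polylogarithmic in the dimension.

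The closest results concern commuting strategies. Karmarkar, O'Carroll, and Sidford [KOS25, KOS26a] solve games on two simplices with $\widetilde O(\varepsilon^{-2/3})$ matrix-vector products, and leave the parallel depth open. In [KOS26b], they obtain a randomized algorithm of depth $\widetilde O(\varepsilon^{-2/3})$ for games between a Euclidean ball and a simplex.

Deterministic gradient methods cannot attain this rate for (1). The map $X\mapsto(2\operatorname{Re}X_{j1})_{j\ge2}$ sends $\mathcal D_n$ onto a Euclidean unit ball. Thus (1) includes games on two balls, for which such methods need $\Omega(1/\varepsilon)$ queries in high dimension [OX21]. We therefore allow linear solves, which also have polylogarithmic depth.

Our starting point is the entropic proximal point method. Let $F$ be the skew-symmetric operator of the game, and let $\Psi$ be the sum of the two players' softmax functions $\log\operatorname{tr}e^{(\cdot)}$. A step of size $\eta$ replaces the center $H$ by the solution of

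$$
G=H-\eta F\nabla\Psi(G).\tag{2}
$$

Every such step decreases $\Psi$, and the total decrease is at most $\log(nm)$. Moreover, $T$ steps of size $\eta$ give accuracy $O(\log(nm)/(\eta T))$. Suppose that (2) is easy whenever its decrease is at most of order $\eta^{-2}$, and that otherwise a shorter step achieves a decrease of this order. Then $\widetilde O(\eta^2)$ steps give accuracy $\eta^{-3}$. This is the large-step accounting of Monteiro and Svaiter [MS12], which is also used in [KOS25].

The difficulty is to solve (2). For the vector softmax, a bounded change of the argument changes the Hessian by a bounded factor [CJJ+20]. For matrices this is false. Take $\Psi(G)=\log\operatorname{tr}e^G$ and

$$
G=\begin{pmatrix}0&0\\0&-K\end{pmatrix},\qquad V=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad U=\begin{pmatrix}0&0\\0&1\end{pmatrix}.
$$

Then $D^2\Psi(G)[U,U]\le e^{-K}$. On the other hand,

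$$
\Psi(G+V+tU)=\tfrac{t-K}{2}+\log\Big(2\cosh\tfrac12\sqrt{(K-t)^2+1}\Big),
$$

so $D^2\Psi(G+V)[U,U]\sim1/(2K^3)$ as $K\to\infty$.

What survives is a bound on the third derivative when all three directions coincide. We measure a direction by the larger of its spectral width and $\eta$ times its Hessian norm. Polarization then extends the bound to three different directions and makes this mixed norm stable. Skew-symmetry shows that Newton systems are well behaved in the same norm. A continuation of logarithmic length reaches the region where Newton's method converges, and a search over $\eta$ supplies its starting point. These ingredients define *Implicit Newton Search* (INS).

### 1.1 Problem setting and oracle model

Let $\mathcal Z$ be a nonempty compact convex subset of a finite-dimensional Euclidean space. Its support function and *width seminorm* are

$$
h(V):=\max_{z\in\mathcal Z}\langle z,V\rangle,\qquad \|V\|:=h(V)+h(-V)=\max_{z,z'\in\mathcal Z}\langle z-z',V\rangle .
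$$

**Assumption 1 (Skew operator).** The linear map $F$ satisfies $F^*=-F$ and $|\langle z',Fz\rangle|\le1/4$ for all $z,z'\in\mathcal Z$.

It follows that

$$
\|Fz\|\le\tfrac12,\qquad\|F(z-z')\|\le1\qquad(z,z'\in\mathcal Z).\tag{3}
$$

We measure accuracy by $\operatorname{gap}(z):=h(-Fz)$. This quantity is nonnegative on $\mathcal Z$, since $\langle z,Fz\rangle=0$.

**Assumption 2 (Smoothing along lines).** There are $\Theta\ge1$ and a convex $C^3$ function $\Psi$ on the whole space such that $h\le\Psi\le h+\Theta$ and

$$
|D^3\Psi(G)[V,V,V]|\le\|V\|\,D^2\Psi(G)[V,V]\qquad\text{for all }G,V.\tag{4}
$$

**Remark 1 (Games).** Let $f(x,y)=\langle y,Ax\rangle$ satisfy $|f|\le1$ on $\mathcal Z=\mathcal X\times\mathcal Y$. Then $F(x,y):=\frac18(A^*y,-Ax)$ satisfies Assumption 1, and $8\operatorname{gap}(x,y)$ is the duality gap. Support functions and widths add over products. Hence the sum of smoothings of $\mathcal X$ and $\mathcal Y$ satisfies Assumption 2, with the sum of their parameters.

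We write

$$
P(G):=\nabla\Psi(G),\qquad J_G:=\nabla^2\Psi(G),\qquad\|V\|_G:=\langle V,J_GV\rangle^{1/2}.
$$

A *Newton step* evaluates $\Psi$, $P$, and $J$ at a constant number of points and solves one linear system with matrix $I+\tau FJ_G$, where $\tau>0$.

### 1.2 Contributions

- We prove that $O(\Theta\,\varepsilon^{-2/3}\log^2(2/\varepsilon))$ Newton steps give $\operatorname{gap}\le\varepsilon$ under Assumptions 1 and 2 (Theorem 1). The analysis needs only the single-direction inequality (4), and it tolerates rounding errors.

- We solve quantum zero-sum games by polynomial-size Boolean circuits of depth $\widetilde O(\varepsilon^{-2/3})$ (Theorem 2), and obtain the corresponding bound for semidefinite programs (Corollary 1). To our knowledge, the best previous depth with polynomial work and polylogarithmic dependence on the dimension was $\widetilde O(1/\varepsilon)$.

- We verify Assumption 2 for every hyperbolic polynomial, with $\Theta$ logarithmic in its degree (Theorem 3). This includes all symmetric cones.

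## 2 Algorithm: Implicit Newton Search

For a target $\varepsilon\in(0,1]$, set

$$
k:=\big\lceil\tfrac13\log_2\tfrac1\varepsilon\big\rceil,\quad\bar\eta:=2^k,\quad\kappa:=2^{-36}\bar\eta^{-2},\quad\zeta:=2^{-40}\bar\eta^{-4},\quad\ell:=4k+30,\quad T_0:=\lceil\Theta/\kappa\rceil .
$$

Here $\bar\eta$ is the largest step size, $\kappa$ is the unit in which we measure decrease, and $\zeta$ is the rounding tolerance. We have not optimized the constants.

---

**Algorithm 1** INS: Implicit Newton Search

**Initialize** $H\gets0$. Perform searches until $T_0$ steps with $\eta=\bar\eta$ have been taken.

Each search starts from $\eta'\gets0$, $R\gets P(H)$, $\sigma\gets\kappa$, and repeats the following trial.

1. **Phase 1: Prediction.** Set $\eta\gets\eta'+\sigma$ and $G_0\gets H-\eta FR$.

2. **Phase 2: Newton continuation.** For $j=0,\dots,\ell-1$, set $\tau_j\gets\min\{2^j,\eta\}$ and solve for $G_{j+1}$:
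$$
G_{j+1}=H-(\eta-\tau_j)FR-\tau_jF\big[P(G_j)+J_{G_j}(G_{j+1}-G_j)\big].\tag{5}
$$

3. **Phase 3: Acceptance and step-size update.** Set $Z\gets P(G_\ell)$ and $H^+\gets H-\eta FZ$. Evaluate
$$
M:=\Psi(H^+)-\Psi(G_\ell)-\langle Z,H^+-G_\ell\rangle,\qquad\Delta:=\Psi(H)-\Psi(H^+).
$$
   The trial is *accepted* if $M\le\kappa/2$, and *rejected* otherwise.
   - If it is accepted and either $\eta=\bar\eta$ or $\Delta\ge3\kappa$, take the step: record $(\eta,Z)$, set $H\gets H^+$, and end the search.
   - If it is accepted and neither condition holds, set $(\eta',R)\gets(\eta,Z)$.
   - If no trial of this search has been rejected, set $\sigma\gets\eta'$. Otherwise set $\sigma\gets\max\{\sigma/2,\kappa\}$.

**Output** $\bar Z:=\sum_t\eta_tZ_t\big/\sum_t\eta_t$, where the sums run over the recorded steps.

---

### 2.1 Algorithmic conventions

**Rounding.** Each stored vector, meaning each $G_j$ and each new center, may be perturbed by a vector $W$ with $\max_{z\in\mathcal Z}|\langle z,W\rangle|\le\zeta/2$. In particular, $\|W\|\le\zeta$. The tests may use values of $M$ and $\Delta$ with additive error at most $\kappa/4$. The symbols $R$ and $Z$ denote exact gradients at stored points.

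**Certified pairs.** Let $\Psi^*$ be the convex conjugate of $\Psi$, and define the Fenchel–Young gap

$$
S(z,G):=\Psi^*(z)+\Psi(G)-\langle z,G\rangle\ge0 .
$$

It satisfies $S(P(G),G+V)=\Psi(G+V)-\Psi(G)-\langle P(G),V\rangle$. For a fixed center $H$, put

$$
\Delta(\eta,z):=\Psi(H)-\Psi(H-\eta Fz),\qquad M(\eta,z):=S(z,H-\eta Fz).
$$

These are the quantities evaluated in Phase 3. Since $\langle z,Fz\rangle=0$,

$$
M(\eta,z)=S(z,H)-\Delta(\eta,z).\tag{6}
$$

A pair $(\eta,z)$ is *certified* if $M(\eta,z)\le\kappa$. By (6), a certified pair has $\Delta(\eta,z)\ge-\kappa$. The initial pair $(0,P(H))$ and every accepted pair are certified.

**Exact steps.** Lemma 1(a) below and Brouwer's theorem show that $z\mapsto P(H-\eta Fz)$ has a fixed point in $\mathcal Z$. For each $\eta$, fix one such point $Z^\star$, and write

$$
G^\star:=H-\eta FZ^\star,\qquad d(\eta):=\Delta(\eta,Z^\star).
$$

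These quantities appear only in the analysis.

### 2.2 A stable mixed norm

**Lemma 1 (Estimates along lines).** *For all $G,G',V$ and all real $t$, the following hold.*

*(a) $P(G)\in\mathcal Z$, and $\Psi^*$ is finite on $\mathcal Z$.*

*(b) $e^{-|t|\|V\|}\|V\|_G^2\le\|V\|_{G+tV}^2\le e^{|t|\|V\|}\|V\|_G^2$.*

*(c) $\|V\|_G\le\|V\|$. Consequently,*
$$
|\langle V,P(G)-P(G')\rangle|\le\|V\|\,\|G-G'\|,\qquad S(P(G),G+V)\le\tfrac12\|V\|^2 .
$$

*(d) If $\|V\|\le1$, then $S(P(G),G+V)\le\|V\|_G^2$.*

*(Proof in the appendix.)*

Part (b) controls the Hessian only in the direction of motion. To control the other directions, define for $\lambda\ge1$

$$
N_{\lambda,G}(V):=\max\{\|V\|,\ \lambda\|V\|_G\}.
$$

This is a seminorm, and we omit $\lambda$ when it is fixed.

**Lemma 2 (Stability).** *Fix $\lambda\ge1$. For all $G,U,V,W$,*

$$
\lambda^2|D^3\Psi(G)[U,V,W]|\le5\,N_G(U)N_G(V)N_G(W).\tag{7}
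$$

*If $N_G(U)\le1/10$, then for all $V$ and $t\in[0,1]$,*

$$
\tfrac12N_G(V)\le N_{G+tU}(V)\le2N_G(V),\tag{8}
$$

$$
\lambda^2\big|\langle P(G)-P(G+U)+J_{G+U}U,\ V\rangle\big|\le20\,N_G(U)^2N_G(V).\tag{9}
$$

*Proof.* Write $\mathcal T:=\lambda^2D^3\Psi(G)$ and $\mathcal T[V]^3:=\mathcal T[V,V,V]$. By (4), $|\mathcal T[V]^3|\le N_G(V)^3$. The polarization identity reads

$$
\mathcal T[U,V,W]=\frac1{48}\sum_{s\in\{\pm1\}^3}s_1s_2s_3\,\mathcal T[s_1U+s_2V+s_3W]^3 .
$$

If the three arguments have mixed norm at most one, its right-hand side is at most $8\cdot27/48<5$ in absolute value. Homogeneity gives (7).

Now suppose that $N_G(U)\le1/10$. Lemma 1(b) gives $N_{G+tU}(U)\le e^{1/20}/10\le1/5$ on $[0,1]$. The function $u(t):=N_{G+tU}(V)^2$ is the maximum of a constant and a $C^1$ function. By (7), almost everywhere,

$$
|u'(t)|\le\lambda^2|D^3\Psi(G+tU)[U,V,V]|\le u(t).
$$

Grönwall's inequality gives $u(0)/e\le u(t)\le e\,u(0)$, which implies (8).

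Finally, Taylor's formula at $G+U$ writes the inner product in (9) as

$$
\int_0^1(1-t)\,D^3\Psi(G+(1-t)U)[U,U,V]\,dt .
$$

Applying (7) and (8) gives the constant $\frac12\cdot5\cdot2^3=20$. ∎

The next lemma shows that the Newton system does not amplify errors measured in the dual of the mixed norm, even when $\tau$ is large.

**Lemma 3 (Newton systems).** *Let $\lambda\ge1$ and $0<\tau\le\lambda$. The map $I+\tau FJ_G$ is invertible. Suppose that*

$$
(I+\tau FJ_G)E=\tau Fw,\qquad\lambda^2|\langle w,V\rangle|\le\omega N_G(V)\quad\text{for all }V .
$$

*Then $N_G(E)\le3\omega$.*

*Proof.* We have $E=\tau F(w-J_GE)$, so skew-symmetry gives $\langle E,w-J_GE\rangle=0$. If $w=0$, this forces $J_GE=0$ and then $E=0$, which proves invertibility. In general it gives

$$
\lambda^2\|E\|_G^2=\lambda^2\langle w,E\rangle\le\omega N_G(E).\tag{10}
$$

Choose $z,z'\in\mathcal Z$ with $\|E\|=\langle z-z',E\rangle$, and put $V:=F(z'-z)$. By (3) and Lemma 1(c), $\|V\|_G\le\|V\|\le1$, so $N_G(V)\le\lambda$. Therefore

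$$
\|E\|=\tau\langle V,w-J_GE\rangle\le\omega+\lambda\|E\|_G .
$$

Together with (10), this yields

$$
N_G(E)\le\omega+\sqrt{\omega N_G(E)}\le\tfrac32\omega+\tfrac12N_G(E).\qquad∎
$$

### 2.3 Newton continuation

The prediction $G_0$ can be close to $G^\star$ in width and still be far from it in the norm $N_{\bar\eta,G^\star}$. Iteration (5) handles this by making the equation implicit gradually. It doubles the implicit part $\tau_j$ of the step and evaluates the remaining part at the reference point $R$.

**Lemma 4 (Successful trials).** *Suppose that a trial has $0<\eta\le\bar\eta$ and $S(R,G^\star)\le6\kappa$. Then $\|G_j-G^\star\|\le10^{-3}$ for all $j\le\ell$, and*

$$
M(\eta,Z)\le\kappa/4,\qquad|\Delta(\eta,Z)-d(\eta)|\le\kappa/4 .
$$

*In particular, the trial is accepted.*

*(Proof in the appendix.)*

### 2.4 Counting trials

A certified pair at a smaller step size provides the reference point that Lemma 4 needs.

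**Lemma 5 (Comparison of step sizes).** *Let $(\eta',R)$ be certified, and let $\eta'<\eta\le\bar\eta$. Then $S(R,G^\star)\le6\kappa$ in each of the following cases:*

*(i) $\eta-\eta'\le\kappa$;*

*(ii) $\eta\le2\eta'$ and $d(\eta)\le4\kappa$.*

*Proof.* Put $a:=\langle R,FZ^\star\rangle$, so that $|a|\le1/4$. By the definition of $S$,

$$
S(R,G^\star)=S(R,H)-d(\eta)+\eta a .
$$

Convexity at $G^\star$ and skew-symmetry give

$$
\Psi(H-\eta'FR)\ge\Psi(G^\star)+\langle Z^\star,\eta FZ^\star-\eta'FR\rangle=\Psi(G^\star)+\eta'a .
$$

Hence $\eta'a\le d(\eta)-\Delta(\eta',R)$. Substituting this inequality and using (6), we obtain

$$
S(R,G^\star)\le M(\eta',R)+(\eta-\eta')a\le\kappa+(\eta-\eta')a .
$$

In case (i), the last term is at most $\kappa/4$. In case (ii), $\eta'a\le d(\eta)+\kappa\le5\kappa$ and $\eta-\eta'\le\eta'$, so the last term is at most $5\kappa$. ∎

**Lemma 6 (Length of a search).** *Every search ends within $6k+74$ trials. The step that it takes is either* full, *with $\eta=\bar\eta$ and $\Delta(\eta,Z)\ge-\kappa$, or* short, *with $\eta<\bar\eta$ and $\Delta(\eta,Z)\ge2\kappa$.*

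*Proof.* The assertion about the step follows from the tests and (6).

By Lemmas 4 and 5(i), every trial with $\sigma=\kappa$ is accepted. This includes the first trial. All later trials have $\sigma\le\eta'$. By Lemmas 4 and 5(ii), a rejection therefore implies $d(\eta)>4\kappa$.

Until the first rejection, the trial step sizes are $\kappa,2\kappa,4\kappa,\dots$. Since $\bar\eta/\kappa=2^{3k+36}$, the search ends or rejects within $3k+37$ trials.

Suppose that it rejects, and let $\eta''$ denote the most recently rejected step size. From then on the search is a bisection. After each trial, and before $\sigma$ is updated, we have $\eta''=\eta'+\sigma$. This remains true up to and including the first such trial with $\sigma=\kappa$, which occurs within $3k+36$ further trials.

If the search has not ended by then, its next trial has $\eta=\eta''$ and $\sigma=\kappa$. Lemmas 4 and 5(i) show that this trial is accepted with

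$$
\Delta(\eta,Z)\ge d(\eta'')-\kappa/4>15\kappa/4 .
$$

The evaluated decrease exceeds $3\kappa$, so the search ends. ∎

## 3 Complexity analysis

### 3.1 A common bound on Newton steps

**Theorem 1 (Newton complexity).** *Suppose that Assumptions 1 and 2 hold. Then INS, with the rounding allowed in Section 2.1, performs at most $4T_0$ searches and*

$$
O\big(\Theta\,\varepsilon^{-2/3}\log^2(2/\varepsilon)\big)
$$

*Newton steps. Its output satisfies $\bar Z\in\mathcal Z$ and $\operatorname{gap}(\bar Z)\le\varepsilon/16$.*

*Proof.* Consider the state after $t=t_{\rm f}+t_{\rm s}$ steps, of which $t_{\rm f}$ are full and $t_{\rm s}$ are short. Let $\Sigma$ be the sum of their step sizes, and let $\bar Z_t\in\mathcal Z$ be the weighted average of the recorded points.

Up to rounding, the center is $H=-\Sigma F\bar Z_t$. Each rounding changes $h$ and $\Psi$ by at most $\zeta/2$. For $\Psi$, this uses $P(\cdot)\in\mathcal Z$. Since $h\le\Psi$, $\Psi(0)\le\Theta$, and $\zeta\le\kappa$, Lemma 6 gives

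$$
0\le\Sigma\operatorname{gap}(\bar Z_t)\le\Theta+\kappa t_{\rm f}-2\kappa t_{\rm s}+t\zeta\le\Theta+2\kappa t_{\rm f}-\kappa t_{\rm s}.\tag{11}
$$

Throughout the run, $t_{\rm f}\le T_0$ and $\Theta\le\kappa T_0$. Thus (11) gives $t_{\rm s}\le3T_0$, and the method stops within $4T_0$ searches. At termination $\Sigma\ge T_0\bar\eta$, so

$$
\operatorname{gap}(\bar Z)\le3\kappa/\bar\eta\le\varepsilon/16 .
$$

Each search has $O(k+1)$ trials, and each trial has $O(k+1)$ Newton steps. Finally, $T_0=O(\Theta\varepsilon^{-2/3})$. ∎

### 3.2 Quantum games and semidefinite programs

We use Stahl's proof of the Bessis–Moussa–Villani conjecture [Sta13] in the following form. For Hermitian $G$ and $V$, there is a finite positive measure $\mu$ supported on $[\lambda_{\min}(V),\lambda_{\max}(V)]$ such that

$$
\operatorname{tr}e^{G+tV}=\int e^{ts}\,d\mu(s)\qquad(t\in\mathbb R).\tag{12}
$$

This is Stahl's representation of $\operatorname{tr}e^{G-tB}$ for $B=\lambda_{\max}(V)I-V\succeq0$.

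**Proposition 1 (Matrix softmax).** *For $\mathcal Z=\mathcal D_n$, the function $\Psi(G)=\log\operatorname{tr}e^G$ satisfies Assumption 2 with $\Theta=\max\{1,\log n\}$.*

*Proof.* Here $h=\lambda_{\max}$ and $\|V\|=\lambda_{\max}(V)-\lambda_{\min}(V)$, so $h\le\Psi\le h+\log n$. By (12), $D^2\Psi(G)[V,V]$ and $D^3\Psi(G)[V,V,V]$ are the second and third central moments of $\mu$, normalized to have mass one. This proves convexity. The measure is supported on an interval of length $\|V\|$, which proves (4). ∎

**Theorem 2 (Quantum zero-sum games).** *INS computes an $\varepsilon$-equilibrium of (1) in*

$$
O\big(\log(2nm)\,\varepsilon^{-2/3}\log^2(2/\varepsilon)\big)
$$

*Newton steps. If the entries of $Q$ have rational real and imaginary parts, of total bit length $b$, then an $\varepsilon$-equilibrium can be computed by uniform Boolean circuits of size $\operatorname{poly}(b,1/\varepsilon)$ and depth $\varepsilon^{-2/3}\operatorname{polylog}(b/\varepsilon)$.*

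*(Proof in the appendix.)*

**Corollary 1 (Semidefinite programs).** *Consider a program with rational data,*

$$
\mathrm{OPT}=\max\{\operatorname{tr}(CX):\ X\succeq0,\ \operatorname{tr}X\le r_{\rm p},\ \operatorname{tr}(A_iX)\le c_i\ \ (i\le m)\},
$$

*where $\|C\|_{\rm op},\|A_i\|_{\rm op}\le1$ and $|c_i|\le r_{\rm p}$. Suppose that the $m$ inequalities have an optimal Lagrange multiplier $y\ge0$ with $\|y\|_1\le r_{\rm d}$, where $r_{\rm d}\ge1$ is given. For $0<\varepsilon\le r_{\rm p}r_{\rm d}$, the value $\mathrm{OPT}$ can be computed to additive error $\varepsilon$ in depth*

$$
\widetilde O\big((r_{\rm p}r_{\rm d}/\varepsilon)^{2/3}\big),
$$

*with work polynomial in the input length and $r_{\rm p}r_{\rm d}/\varepsilon$.*

*Proof.* By the multiplier assumption, $\mathrm{OPT}$ is the saddle value of

$$
\operatorname{tr}(CX)+\sum_iy_i\big(c_i-\operatorname{tr}(A_iX)\big)
$$

on $\{y\ge0,\ \|y\|_1\le r_{\rm d}\}\times\{X\succeq0,\ \operatorname{tr}X\le r_{\rm p}\}$. These sets are linear images of $\mathcal D_{m+1}$ and $\mathcal D_{n+1}$, obtained by taking a scaled partial diagonal and a scaled principal block. The unit-trace constraints make the payoff bilinear, and its absolute value is at most $3r_{\rm p}r_{\rm d}$. Rescale and apply Theorem 2. The payoff at an approximate equilibrium differs from the saddle value by at most the duality gap. ∎

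**Remark 2 (Depth and work).** Theorem 2 is a statement about depth. A Newton step solves a linear system in $n^2+m^2$ unknowns and costs more work than a gradient step. Compared with the $\widetilde O(\sqrt{n+m})$ iterations of a standard interior-point method, the bound is smaller when $\varepsilon\gg(n+m)^{-3/4}$.

### 3.3 Hyperbolicity cones

A real homogeneous polynomial $p$ of degree $q$ is *hyperbolic* in direction $e$ if $p(e)\neq0$ and, for every $G$, the roots $\lambda_1(G),\dots,\lambda_q(G)$ of $r\mapsto p(re-G)$ are real. The associated strategy set is the base of the dual cone,

$$
\mathcal Z_p:=\{z:\ \langle z,G\rangle\le\lambda_{\max}(G)\ \text{for all }G\}.
$$

Simplices, Euclidean balls, and sets of density matrices all arise in this way.

**Theorem 3 (Hyperbolic games).** *Let $p_1,p_2$ be hyperbolic of degrees $q_1,q_2$, and let $f$ be bilinear with $|f|\le1$ on $\mathcal Z_{p_1}\times\mathcal Z_{p_2}$. Using the smoothing $\log\sum_ie^{\lambda_i(G)}$ for each player, INS computes an $\varepsilon$-equilibrium in*

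$$
O\big(\log(2q_1q_2)\,\varepsilon^{-2/3}\log^2(2/\varepsilon)\big)
$$

*Newton steps.*

*Proof.* Fix one polynomial $p$ of degree $q$. The power sums of the roots are polynomials in $G$, and the roots grow at most linearly in $G$, also for complex $G$. Hence $\sum_ie^{\lambda_i(G)}$ is entire, and its logarithm $\Psi$ is smooth on the real space.

The Lax conjecture, proved in [HV07, LPR05], states that a trivariate polynomial of degree $q$ that is hyperbolic in direction $(1,0,0)$ and equals one there has a monic real symmetric $q\times q$ determinantal representation. Thus, for any $G$ and $V$, there are real symmetric $A,B$ with

$$
p(re-sG-tV)=p(e)\det(rI-sA-tB).
$$

The roots of $sG+tV$ are therefore the eigenvalues of $sA+tB$. It follows that $\lambda_{\max}$ is sublinear, so it is the support function of $\mathcal Z_p$. It also follows that

$$
\Psi(G+tV)=\log\operatorname{tr}e^{A+tB},\qquad\|V\|=\lambda_{\max}(B)-\lambda_{\min}(B).
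$$

Proposition 1 now gives convexity and (4), and clearly $h\le\Psi\le h+\log q$. Apply Remark 1 and Theorem 1. ∎

## 4 Related work

**Quantum and conic games.** The $\widetilde O(1/\varepsilon)$ rate for matrix strategies goes back to Nemirovski and Nesterov [Nem04, Nes07]. Optimistic versions attain it for quantum games [VVM+25] and symmetric cone games [BLLV25]. Linear convergence with instance-dependent constants is studied in [SVX25], and lower bounds for optimistic matrix mirror prox in [SVX26]. Our bounds hold uniformly over the normalized instances. Recent interior-point methods for semidefinite programs, such as [SZ26], address high accuracy and have polynomial dependence on the dimension.

**Long proximal steps.** Equation (2) is Nemirovski's conceptual prox method [Nem04], a Bregman version of the proximal point method [Roc76]. Searching for a step size that balances length against movement is due to Monteiro and Svaiter [MS12]. Their $\varepsilon^{-2/3}$ bound counts linearized variational inequalities over the feasible set. For a bilinear game, one such subproblem can be as hard as the game itself, whereas our steps are unconstrained linear systems.

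The entropic version of this search on simplices is developed in [KOS25, KOS26a], where the subproblems are controlled through entrywise multiplicative stability. Ball acceleration [CJJ+20] similarly relies on Hessian stability, and it underlies the parallel algorithm of [KOS26b]. Lemmas 2–4 replace this requirement.

**Third-derivative conditions.** Inequality (4) is a single-direction form of the generalized self-concordance introduced by Bach [Bac10]. Li and Cevher [LC19] used an inequality of this type for the matrix log-partition function in the analysis of a line search. Norms that combine a maximum norm with a weighted Euclidean norm appear in the interior-point method of Lee and Sidford [LS14]. The steps specific to our argument are polarization in such a norm, the bound on skew Newton systems, and the continuation (5).

## 5 Conclusion

Depth $1/\varepsilon$ is not a barrier for quantum zero-sum games or for normalized semidefinite programs. The proof does not need a stable Hessian. A third-derivative bound along lines already makes the mixed norm stable, and this is enough to implement long proximal steps with polylogarithmically many linear solves each. Because the assumption concerns only lines, it passes from matrices to all hyperbolic polynomials.

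We do not prove that the exponent $2/3$ is optimal for parallel algorithms. It also remains open whether the same depth can be reached with work comparable to that of mirror prox.

## A Proofs

### A.1 Auxiliary results

**Proof of Lemma 1.**

*Part (a).* For $t>0$,

$$
\Psi(G)+t\langle P(G),V\rangle\le\Psi(G+tV)\le h(G)+t\,h(V)+\Theta .
$$

Letting $t\to\infty$ gives $\langle P(G),V\rangle\le h(V)$ for every $V$, so $P(G)\in\mathcal Z$. For $z\in\mathcal Z$, the bounds $\Psi\ge h$ and $\Psi(0)\le\Theta$ give $-\Theta\le\Psi^*(z)\le0$.

*Part (b).* Let $\varphi(t):=\Psi(G+tV)$. By (4), $|\varphi'''|\le\|V\|\varphi''$. Grönwall's inequality proves both bounds.

*Part (c).* By (a), $\varphi'$ takes values in $[-h(-V),h(V)]$. Thus $\int_{\mathbb R}\varphi''\le\|V\|$. If $\|V\|=0$, then $\varphi''=0$. Otherwise, the lower bound in (b) gives $2\varphi''(0)/\|V\|\le\|V\|$. In both cases $\|V\|_G\le\|V\|$. Integrating the Hessian along a segment and applying Cauchy–Schwarz gives the first consequence. Taylor's formula gives the second.

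*Part (d).* By (b),

$$
S(P(G),G+V)=\int_0^1(1-t)\varphi''(t)\,dt\le(e-2)\|V\|_G^2 .\qquad∎
$$

**Proof of Lemma 4.** Set $\beta:=10^{-5}$, so that $6\kappa\le\beta^2/\bar\eta^2$. Define

$$
\lambda_j:=\min\{2^j,\bar\eta\},\qquad E_j:=G_j-G^\star,\qquad e_j:=N_{\lambda_j,G^\star}(E_j).
$$

*Step 1: Error of the reference point.* For $\|V\|\le1$, the inequality $S(R,G^\star+V)\ge0$ and Lemma 1(d) give

$$
\langle R-Z^\star,V\rangle\le S(R,G^\star)+S(Z^\star,G^\star+V)\le\frac{\beta^2}{\bar\eta^2}+\|V\|_{G^\star}^2 .
$$

Let $1\le\lambda\le\bar\eta$ and $N_{\lambda,G^\star}(V)\le1$. Apply the last inequality to $\pm sV$ with $s:=\beta\lambda/\bar\eta\le1$, and divide by $s$. This gives $|\langle R-Z^\star,V\rangle|\le2\beta/(\lambda\bar\eta)$. By homogeneity,

$$
\lambda\bar\eta\,|\langle R-Z^\star,V\rangle|\le2\beta\,N_{\lambda,G^\star}(V)\qquad\text{for all }V .\tag{13}
$$

Before rounding, $E_0=\eta F(Z^\star-R)$. By Lemma 1(c), $N_{1,G^\star}=\|\cdot\|$. Thus (3) and (13), with $\lambda=1$, give

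$$
e_0\le\eta\max_{z,z'\in\mathcal Z}\langle F(z'-z),Z^\star-R\rangle+\zeta\le2\beta+\zeta\le10^{-3}.
$$

*Step 2: One Newton step.* Suppose that $e_j\le10^{-3}$, and write $\lambda:=\lambda_j$ and $\tau:=\tau_j\le\lambda$. Let $E'$ be the value of $G_{j+1}-G^\star$ before rounding. Subtracting

$$
G^\star=H-(\eta-\tau)FZ^\star-\tau FZ^\star
$$

from (5) gives $(I+\tau FJ_{G_j})E'=\tau Fw$, where

$$
w:=\big[P(G^\star)-P(G_j)+J_{G_j}E_j\big]+\frac{\eta-\tau}{\tau}(Z^\star-R).
$$

Let $\chi_j:=1$ if $\tau<\eta$, and $\chi_j:=0$ otherwise. When $\chi_j=1$, we have $\tau=\lambda$. Apply (9) to the bracket and (13) to the last term, and then use (8) to change the base point:

$$
\lambda^2|\langle w,V\rangle|\le(20e_j^2+2\beta\chi_j)\,N_{\lambda,G^\star}(V)\le2(20e_j^2+2\beta\chi_j)\,N_{\lambda,G_j}(V).
$$

Lemma 3 now gives $N_{\lambda,G_j}(E')\le6(20e_j^2+2\beta\chi_j)$. Returning to the base point $G^\star$ costs a factor of two. Replacing $\lambda_j$ by $\lambda_{j+1}$ costs at most another factor of two. Rounding adds at most $\bar\eta\zeta$. Therefore

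$$
e_{j+1}\le480e_j^2+48\beta\chi_j+\bar\eta\zeta .\tag{14}
$$

The right-hand side is at most $10^{-3}$. By induction, $e_j\le10^{-3}$ for all $j\le\ell$.

*Step 3: Final accuracy.* For $j\ge k$, we have $\chi_j=0$, so (14) gives $e_{j+1}\le e_j/2+\bar\eta\zeta$. Since $\ell-k=3k+30$ and $e_k\le2^{-9}$,

$$
\|E_\ell\|\le e_\ell\le2^{-3k-39}+2\bar\eta\zeta=\frac{\kappa}{4\bar\eta}.
$$

Now $H^+-G^\star=-\eta F(Z-Z^\star)$. By (3) and Lemma 1(c), $\|H^+-G^\star\|\le\eta\|E_\ell\|$. Hence $\|H^+-G_\ell\|\le2\bar\eta\|E_\ell\|\le\kappa/2$, and

$$
M(\eta,Z)=S(P(G_\ell),H^+)\le\kappa^2/8\le\kappa/4 .
$$

Finally, the mean value theorem and Lemma 1(a) provide $z\in\mathcal Z$ with

$$
|\Delta(\eta,Z)-d(\eta)|=|\langle z,H^+-G^\star\rangle|=\eta|\langle Fz,Z-Z^\star\rangle|\le\tfrac12\eta\|E_\ell\|\le\kappa/4 .\qquad∎
$$

### A.2 Complexity results

**Proof of Theorem 2.** Proposition 1, Remark 1, and Theorem 1 give the number of Newton steps and a duality gap of at most $\varepsilon/2$. It remains to implement each step within the tolerances of Section 2.1. Below, "polynomial" means polynomial in $b$ and $1/\varepsilon$.

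*Step 1: Bounded iterates.* Adding a multiple of the identity to either block of $G_j$ changes neither $P(G_j)$, $J_{G_j}$, the next iterate, the tests, nor any width. We may therefore store each block of $G_j$ with its first diagonal entry equal to zero. Its entries are then bounded in modulus by $\|G_j\|$.

Each block of $Fz$ has operator norm at most $1/8$ for $z\in\mathcal Z$, and there are at most $4T_0$ steps. With rounding errors of operator norm at most $\zeta/4$ per block, every center has blocks of operator norm at most $T_0\bar\eta$. Thus $\|H\|\le4T_0\bar\eta$.

In a trial covered by Lemma 4, it follows that $\|G_j\|\le K:=5T_0\bar\eta$ for all $j$. We reject a trial as soon as a stored entry exceeds $K$ in modulus. This rule never affects a trial covered by Lemma 4, so Lemma 6 remains valid. All stored matrices now have polynomial norm and can be rounded to $O(\log(b/\varepsilon))$ bits per entry.

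*Step 2: Evaluating one step.* On each block,

$$
P(G)=\frac{e^G}{\operatorname{tr}e^G},\qquad J_GV=\frac{D\exp(G)[V]}{\operatorname{tr}e^G}-\langle P(G),V\rangle P(G),
$$

and $D\exp(G)[V]$ is the upper right block of $\exp\begin{pmatrix}G&V\\0&G\end{pmatrix}$. The norms are polynomial, so a polynomial number of Taylor terms gives these exponentials to any prescribed polynomial number of bits. Since $\operatorname{tr}e^G\ge e^{-\|G\|_{\rm op}}$, this determines $\Psi$, $P$, and $J$ to any inverse-polynomial accuracy.

The Newton system has polynomial condition number. Indeed, pairing $(I+\tau FJ_G)E=w$ with $J_GE$ gives $\|E\|_G\le\|w\|_G$. In Euclidean norms, it follows that

$$
\|E\|_2\le\big(1+\tau\|F\|_{2\to2}\|J_G\|_{2\to2}\big)\|w\|_2 .
$$

Both operator norms are polynomial, by $|f|\le1$ and Lemma 1(c). Inverse-polynomial accuracy in the data therefore gives the accuracy required in Section 2.1.

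Iterated products and inverses of rational matrices, as well as integer division, have uniform circuits of polynomial size and polylogarithmic depth [Csa76, BCP83, BCH86]. Scalar logarithms reduce to these operations by scaling and a Taylor series. Each Newton step and each test thus has depth $\operatorname{polylog}(b/\varepsilon)$. Unrolling the number of steps allowed by Theorem 1 gives the stated size and depth.

*Step 3: Output.* Accumulate $\bar Z$ to inverse-polynomial accuracy. Mix each block with weight $\varepsilon/32$ of the maximally mixed state, and round it to a rational Hermitian matrix of trace one. With sufficiently fine rounding, the result is a density matrix that differs from the corresponding block of $\bar Z$ by at most $\varepsilon/8$ in trace norm. The duality gap is $1$-Lipschitz in each block with respect to this norm. The final gap is therefore at most $\varepsilon/2+\varepsilon/4\le\varepsilon$. ∎
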